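\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}

\begin{document}

\title[Viscous gravity currents and the Cox--Voinov law]{The vanishing surface tension limit for viscous gravity currents and the Cox--Voinov law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional thin film equation with gravity, capillary length $\eps$ and Navier slip length $\lambda$. Setting both parameters to zero gives the porous medium equation, the classical model of a viscous gravity current. We prove that this is the correct limit if and only if $\eps\log(1/\lambda)\to0$, and that $\eps\log(1/\lambda)$ is the optimal rate in the $1$-Wasserstein distance. If this quantity has a finite positive limit, weak solutions converge, up to a subsequence, to a solution of a free boundary problem. Its front is a jump which moves by the Cox--Voinov law, with the exact constant. If the limit is infinite, the front does not advance.
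\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A thin layer of viscous liquid on a horizontal plate is described, in the lubrication approximation, by
\begin{equation}\label{eq:TF}
\partial_t h+\partial_x\big((h^3+\lambda h^2)\,(\eps^2h_{xxx}-h_x)\big)=0 .
\end{equation}
Here $h\geq0$ is the height of the layer, $\eps$ is the capillary length divided by the horizontal scale, and $\lambda$ is proportional to the slip length divided by the vertical scale. We work on $(0,1)$ with $h_x=0$ and no flux at the endpoints, and we normalize the mass to one. The liquid wets the plate completely, so the microscopic contact angle is zero.

For a large current both parameters are small. The classical theory of Lopez, Miller and Ruckenstein \cite{LMR} and of Huppert \cite{Huppert} neglects them and uses the porous medium equation
\begin{equation}\label{eq:PME}
\partial_t u=\tfrac14\,\partial_x^2u^4 .
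\end{equation}
This step is singular. The fronts of \eqref{eq:PME} move, whereas for $\eps>0$ and $\lambda=0$ a moving wedge of liquid dissipates energy at an infinite rate \cite{HS}. For small $\lambda$, matched asymptotics predict the Cox--Voinov law \cite{Voinov,Tanner,Cox}: the speed of the front is proportional to the cube of the apparent contact angle divided by $\log(1/\lambda)$. Its effect on heavy drops was studied formally in \cite{Hocking,BHRR}. Two questions arise. When is \eqref{eq:PME} a valid approximation of \eqref{eq:TF}? When it is not, do general solutions obey the Cox--Voinov law?

Existence and propagation of support for thin film equations with a porous medium term are studied in \cite{BP94,DGS,Utley}. The rigorous results on the Cox--Voinov law known to us concern the equation without gravity. They cover travelling waves \cite{GGO,GW}, spreading rates up to multiplicative constants \cite{GO}, and a partial identification of the limiting velocity \cite{DM}. In this paper we answer both questions for weak solutions of \eqref{eq:TF}.

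Throughout, $0<\lambda\leq\eps\leq\frac12$ and
$$
L=\log(1/\lambda),\qquad M(h)=h^3+\lambda h^2,\qquad w=\eps^2h_{xxx}-h_x,\qquad J=M(h)\,w .
$$
Expressions containing $h_{xx}$ or $w$ are set to zero on $\{h=0\}$, and integrals without limits are over $(0,1)$. We write
$$
\mathcal E=\frac12\int(h^2+\eps^2h_x^2)\diff x,\qquad D=\int M(h)\,w^2\diff x,\qquad m(x)=\int_x^1h\diff y .
$$
The $1$-Wasserstein distance $\mathcal W_1$ between two densities is the $L^1$ distance between their functions $m$. We fix a bound $E$ on the energy. A \emph{profile} is a function $0\leq h\in C^1[0,1]$ of mass one which is $H^3$ on compact subsets of $\{x\in[0,1]:h>0\}$ and satisfies $h_x(0)=h_x(1)=0$, $\mathcal E\leq E$ and $D<\infty$.

\begin{Ass}\label{ass}
By a solution of \eqref{eq:TF} with initial condition $h_0$ we mean a function $h\in C([0,\infty)\times[0,1])$ with $h(0)=h_0$ such that:
\begin{enumerate}[label=($\mathrm A_{\arabic*}$)]
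\item $h(t)$ is a profile for a.e. $t>0$,
\item $\int_0^\infty D\diff t\leq E$,
\item $\partial_tm=J$ in the sense of distributions.
\end{enumerate}
\end{Ass}

These are the usual zero contact angle solutions of \cite{BF,BBD,BP96}. They exist for every nonnegative $h_0$ of mass one and energy at most $E$, see Appendix \ref{app}. Our results apply to every such solution. Equation \eqref{eq:PME} is also taken with no flux conditions. For bounded data of mass one it has a unique weak solution, which satisfies $u^4\in L^2(0,T;H^1)$, is continuous for $t>0$, and tends to $1$ as $t\to\infty$ \cite{Vazquez}.

\subsection{The main result in the subcritical regime}

\begin{thm}\label{thm:rate}
Let $h$ and $u$ solve \eqref{eq:TF} and \eqref{eq:PME} with the same initial condition. There is $C=C(E)$ such that, for all $t\geq0$,
\begin{equation}\label{eq:rate}
\mathcal W_1(h(t),u(t))\leq C\,\big(\eps L+\lambda\sqrt t\,\big).
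\end{equation}
\end{thm}

Nothing is assumed about the support of the initial condition or the free boundary of $u$. We evaluate both fluxes on the same density and estimate the distance rather than its square, as in the stability formula of Carrillo, Gwiazda and Skrzeczkowski \cite{CGS}. Here a part of the difference of the fluxes is only controlled as the derivative of a small function, and we absorb it into the dissipation of \eqref{eq:PME}.

\subsection{The main result in the critical regime}
We now release the liquid from an interval $(0,s_0)$ with $0<s_0<1$. By reflection, this also describes a symmetric drop. The limit problem is
\begin{equation}\label{eq:FBP}
\partial_tu=\tfrac14\,\partial_x^2u^4\quad\text{for }0<x<s(t),\qquad
\dot s=-u^2u_x=\frac{u^3}{3\kappa}\quad\text{at }x=s(t).
\end{equation}

\begin{thm}\label{thm:CV}
Let $\eps_k\to0$ and $\eps_kL_k\to\kappa\in(0,\infty)$. Let $h_k$ be corresponding solutions of \eqref{eq:TF}, with a common bound $E$. Suppose that $h_k(0)$ vanishes on $[s_0,1]$ and converges in $L^1$ to a function $u_0$ which is positive a.e. in $(0,s_0)$.

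Then, along a subsequence, $h_k\to u$ in $L^4((0,T)\times(0,1))$ for all $T$, and $\mathcal W_1(h_k(t),u(t))\to0$ locally uniformly in $t$. There is a continuous function $s:[0,\infty)\to[0,1]$ with $s(0)=s_0$ such that the following holds before the time $T_*=\inf\{t:s(t)=1\}\in(0,\infty]$.
\begin{enumerate}[label=(\roman*)]
\item We have $u=0$ for $x>s(t)$. The derivative $\partial_xu^4$, taken in the open set $\{x<s(t)\}$, belongs to $L^{4/3}(\{x<s(t),\,t<T\})$ for every $T<T_*$.
\item For every $\zeta\in C^1_c([0,T_*)\times[0,1])$,
$$
\int_0^{T_*}\!\!\int_0^{s(t)}\Big(u\,\partial_t\zeta-\tfrac14\,\partial_xu^4\,\partial_x\zeta\Big)\diff x\diff t+\int u_0\,\zeta(0,x)\diff x=0 .
$$
\item The front obeys the Cox--Voinov law
\begin{equation}\label{eq:CV}
s(t)=s_0+\frac1{3\kappa}\int_0^tu\big(\tau,s(\tau)-\big)^3\diff\tau .
\end{equation}
\end{enumerate}
\end{thm}

To interpret \eqref{eq:CV}, note that a jump of height $u$ is resolved by a static meniscus of width $\eps$, which meets the plate with slope $u/\eps$. The formal law $3L\dot s=\eps^2(\text{slope})^3$ then gives \eqref{eq:CV}.

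The proof compares two ways of measuring the wetted length. The first one integrates $\frac1L\log(1+h/\lambda)$, up to a small correction. This is the apparent support used by Delgadino and Mellet \cite{DM}, see also \cite{Glasner}. It bounds the speed from below, but microscopic droplets or a precursor film could make it grow faster. The second one integrates $\frac1{2L}\log(1+m/\lambda^2)$, where $m$ is the mass ahead of a point. In the limit it is at least as large as the first. The new ingredient is the pointwise inequality \eqref{eq:key}. It shows that small structures contribute to the second length at most three quarters of what they contribute to the first. Hence they contribute nothing, and the two lengths agree.

\subsection{Pinning and optimality}

\begin{thm}\label{thm:pin}
\emph{(a)} Let $h$ solve \eqref{eq:TF} with $h_0=0$ on $[s_0,1]$, and let $s_0<x_*<1$. There is $C=C(E,s_0,x_*)$ such that
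$$
\int_{x_*}^1h(t,x)\diff x\leq\lambda^{2-C\delta(t)},\qquad \delta(t)=\Big(\frac t{\eps L}\Big)^{2/5}+\Big(\frac tL\Big)^{1/2}.
$$
\emph{(b)} There are $E,T,c,\lambda_0>0$ such that, whenever $\lambda\leq\lambda_0$ and $\eps L\leq1$, some pair $h,u$ as in Theorem \ref{thm:rate} satisfies $\sup_{t\leq T}\mathcal W_1(h(t),u(t))\geq c\,\eps L$.
\end{thm}

Thus the front does not advance if $\eps L\to\infty$, and the rate $\eps L$ is optimal among data of bounded energy. Together, the three theorems determine the range of validity of \eqref{eq:PME}.

\begin{cor}\label{cor}
Let $h_0\in H^1(0,1)$ have mass one, be positive on $[0,s_0)$ and vanish on $[s_0,1]$. Let $h_k$ and $u$ solve \eqref{eq:TF} and \eqref{eq:PME} with this initial condition, where $\lambda_k\leq\eps_k\to0$. Then $\mathcal W_1(h_k(t),u(t))\to0$ for all $t>0$ if and only if $\eps_k\log(1/\lambda_k)\to0$.
\end{cor}

\begin{rem}
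We do not prove uniqueness for \eqref{eq:FBP} in the class (i)--(iii), which is why Theorem \ref{thm:CV} is stated along a subsequence. When $\eps L\to\infty$ we prove pinning but do not identify the equation behind the front. All arguments use that the space dimension is one.
\end{rem}

\subsection{Structure of the paper}
Section \ref{sec:est} collects the identities and estimates used in all regimes. Theorems \ref{thm:rate} and \ref{thm:pin} are proved in Section \ref{sec:rate}. Theorem \ref{thm:CV} and Corollary \ref{cor} are proved in Section \ref{sec:CV}. Appendix \ref{app} recalls how solutions are constructed.

\section{A priori estimates}\label{sec:est}

In this section $C$ depends only on $E$, while $C_*$ may also depend on a point $x_*\in(0,1)$.

\subsection{Estimates for a single profile}
For a profile $h$ we define
\begin{gather*}
n=h\,(h_x^2+\eps^2h_{xx}^2),\qquad N=\int n\diff x,\\
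\Pi=\tfrac12h^2+\tfrac12\eps^2h_x^2-\eps^2hh_{xx},\qquad B=hh_xh_{xx}-\tfrac13h_x^3,\\
S=\eps^2\big(h^3h_{xx}-\tfrac32h^2h_x^2\big),\qquad r=3\eps^2hh_x^3+\lambda h^2w .
\end{gather*}

\begin{lem}\label{lem:id}
The function $hh_{xx}$ is continuous and $N<\infty$. Moreover, $\Pi,B,S\in W^{1,1}(0,1)$ and
\begin{equation}\label{eq:id}
\Pi_x=-hw,\qquad \eps^2B_x=n+hh_xw,\qquad J=-\tfrac14(h^4)_x+S_x+r .
\end{equation}
\end{lem}

\begin{proof}
On $\{h>0\}$ the identities follow by differentiation. Since $M\geq\lambda h^2$, we have $hw\in L^2$. Let $x_0$ be an endpoint of a component of $\{h>0\}$ with $h(x_0)=0$, so that also $h_x(x_0)=0$. By the first identity, $hh_{xx}$ has a limit at $x_0$ within this component. If the limit were nonzero, $h_{xx}$ would have a fixed sign and satisfy $|h_{xx}|\geq c/|x-x_0|$ near $x_0$. This is impossible because $h_x$ is bounded. Hence $\Pi$, $B$ and $S$ tend to zero at $x_0$.

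The function $B$ also vanishes at $0$ and $1$. Integrating the second identity over each component gives $N=-\int hh_xw\diff x<\infty$. So the derivatives of $\Pi,B,S$ are integrable on $\{h>0\}$, and these functions belong to $W^{1,1}(0,1)$ by summation over the components. The continuity of $hh_{xx}$ follows from that of $\Pi$.
\end{proof}

The same argument justifies the other integrations by parts below. The next lemma is a logarithmic endpoint version of the inequalities of Bernis \cite{Bernis}, with gravity included. Related estimates are used in \cite{GO,DM}.

\begin{lem}\label{lem:Bernis}
Every profile satisfies $h^2\leq1+2E/\eps$ and
\begin{gather}
\eps^4\int\frac{h_x^6}{h+\lambda}\diff x\leq CL^2D,\label{eq:B1}\\
\eps^4\|h_x\|_\infty^5+\eps^2\int hh_x^4\diff x+\eps^2\int h^3h_{xx}^2\diff x\leq CLD .\label{eq:B2}
\end{gather}
\end{lem}

\begin{proof}
Since $\min h\leq1$, we have $h^2\leq1+2\int h|h_x|\diff x\leq H^2:=1+2E/\eps$. Define $f$ on $[0,H]$ by $f(0)=0$ and $f'(z)=L+\log\frac{H+\lambda}{z+\lambda}$. As $\lambda\leq\eps$, we have $L\leq f'\leq CL$, and so $Lz\leq f(z)\leq CLz$. The function
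$$
G=\eps^2\big(f(h)h_x^3h_{xx}-\tfrac15f'(h)h_x^5\big)
$$
vanishes at $0$ and $1$, and
$$
G_x=f(h)h_x^3w+\Big[f(h)h_x^4+3\eps^2f(h)h_x^2h_{xx}^2+\frac{\eps^2}5\frac{h_x^6}{h+\lambda}\Big].
$$
Let $Z=\int h_x^6/(h+\lambda)\diff x$. By the Cauchy--Schwarz inequality, $\int|f(h)h_x^3w|\diff x\leq CL\sqrt{DZ}$. Since $\int G_x\diff x=0$, this also bounds the integral of the bracket. We obtain \eqref{eq:B1}, and then
$$
\|G\|_\infty+L\int hh_x^4\diff x\leq CL^2D/\eps^2 .
$$
At a positive maximum of $|h_x|$ we have $h>0$ and $h_{xx}=0$. Hence $\|G\|_\infty\geq\frac15\eps^2L\|h_x\|_\infty^5$, and the first two terms of \eqref{eq:B2} are bounded. For the third, we integrate $(h^3h_xh_{xx}-h^2h_x^3)_x$ to get
$$
\int h^3(h_x^2+\eps^2h_{xx}^2)\diff x=2\eps^2\int hh_x^4\diff x-\int h^3h_xw\diff x\leq CLD+\int h^3h_x^2\diff x+\frac D4 .\qedhere
$$
\end{proof}

We now introduce
$$
\gamma=\frac{h^2}{2\,(m+\lambda^2)} .
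$$
Up to the shift $\lambda^2$, this is the slope of the triangle with height $h(x)$ and area $m(x)$.

\begin{lem}\label{lem:key}
For every profile and every $y\leq x_*<1$ we have $\gamma(y)\leq C_*(1+\|h_x\|_\infty)$ and
\begin{equation}\label{eq:gamma}
\int_0^y\gamma h|w|\diff x\leq C_*\Big(D\,(1+\|h_x\|_\infty)\log\frac2{m(y)+\lambda^2}\Big)^{1/2}.
\end{equation}
Moreover, the function $A=-\gamma^2h_x-\frac23\gamma^3-\gamma hh_{xx}$ belongs to $W^{1,1}(0,1)$ and
\begin{equation}\label{eq:key}
\gamma hw\leq-\eps^2A_x+\tfrac34\,n+\tfrac13\,h\gamma^2\qquad\text{a.e. in }(0,1).
\end{equation}
\end{lem}

\begin{proof}
Integrating $h(x)\geq(h(y)-\|h_x\|_\infty(x-y))_+$ over $(y,1)$ gives
$$
\gamma(y)\leq\max\Big(\|h_x\|_\infty,\frac{h(y)}{1-y}\Big),
$$
and $h\leq1+\|h_x\|_\infty$. Next, \eqref{eq:gamma} follows from the Cauchy--Schwarz inequality, because $M\geq h^3$ and $\gamma^2/h=-\frac12\gamma\,\partial_x\log(m+\lambda^2)$.

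Since $m_x=-h$, we have $h\gamma_x=2\gamma(h_x+\gamma)$. Therefore
\begin{align*}
-A_x&=2\gamma(h_x+\gamma)\gamma_x+\gamma(h_x+\gamma)h_{xx}+hh_{xx}\gamma_x+\gamma hh_{xxx}\\
&=h\big(\gamma_x^2+\tfrac32h_{xx}\gamma_x\big)+\gamma hh_{xxx}\;\geq\;-\tfrac9{16}hh_{xx}^2+\gamma hh_{xxx}.
\end{align*}
Together with $-h_x\gamma\leq\frac34h_x^2+\frac13\gamma^2$, this gives \eqref{eq:key}.
\end{proof}

\subsection{Evolution of the two wetted lengths}
Let
$$
g(h)=\frac1\lambda\int_0^h\log\Big(1+\frac\lambda z\Big)\diff z,\qquad \sigma=\frac1{2L}\log\Big(1+\frac m{\lambda^2}\Big).
$$
Then $0\leq g(h)-\log(1+h/\lambda)\leq1$, $0\leq g'(h)\leq1/h$ and $g''(h)=-h/M(h)$. The function $\sigma$ is nonincreasing in $x$.

\begin{lem}\label{lem:evol}
Let $h$ be a solution. For $\zeta\in C^1[0,1]$ and $0\leq t_1<t_2$,
\begin{equation}\label{eq:entropy}
\Big[\int\zeta g(h)\diff x\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\Big(\zeta n+\zeta'\big(g'(h)J+\eps^2B\big)\Big)\diff x\diff t .
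\end{equation}
Moreover,
\begin{equation}\label{eq:N}
\int_0^\infty N\diff t\leq CL,\qquad \eps^2\int_0^\infty\!\!\int h|h_x|^3\diff x\diff t\leq C\eps L,
\end{equation}
and for a.e. $t$
\begin{equation}\label{eq:sigma}
\int|L\,\partial_t\sigma-\gamma hw|\diff x\leq\sqrt D,\qquad
\int_0^{x_*}|\partial_t\sigma|\diff x\leq C_*\Big(\frac{D^{3/5}}{(\eps L)^{2/5}}+\frac{D^{1/2}}{L^{1/2}}\Big).
\end{equation}
\end{lem}

\begin{proof}
We have $h\in L^\infty(0,\infty;H^1)$ and $J\in L^2((0,\infty)\times(0,1))$. So we may test $\partial_th+\partial_xJ=0$ with $\zeta g'(h+\delta)$ for $\delta>0$. The bounds
$$
|g'(h+\delta)J|\leq(h+\lambda)h|w|,\qquad |g''(h+\delta)h_xJ|\leq|hh_xw|
$$
allow us to let $\delta\to0$ by dominated convergence. Since $g''(h)h_xJ=-hh_xw=n-\eps^2B_x$, we obtain \eqref{eq:entropy}.

Jensen's inequality gives $\int g(h)\diff x\leq CL$, so the choice $\zeta=1$ yields the first bound in \eqref{eq:N}. The second follows since $\eps^2\int h|h_x|^3\diff x\leq C\eps\sqrt{NLD}$ by \eqref{eq:B2}.

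Finally, $L\,\partial_t\sigma=J/(2(m+\lambda^2))$ and
$$
\int\frac{\lambda h^2|w|}{m+\lambda^2}\diff x\leq\lambda\sqrt D\,\Big(\int\frac h{(m+\lambda^2)^2}\diff x\Big)^{1/2}\leq\sqrt D .
$$
This proves the first part of \eqref{eq:sigma}. The second follows from it, \eqref{eq:gamma} and \eqref{eq:B2}.
\end{proof}

We have $\int\lambda h^2|w|\diff x\leq\lambda\sqrt D$. Thus \eqref{eq:B2} and \eqref{eq:N} control the two error terms in the flux \eqref{eq:id}:
\begin{equation}\label{eq:defect}
\int_0^\infty\!\!\int_{\{h>0\}}\frac{S^2}{h^3}\diff x\diff t\leq C\eps^2L,\qquad \int_0^t\!\!\int|r|\diff x\diff\tau\leq C\big(\eps L+\lambda\sqrt t\,\big).
\end{equation}

\section{Proofs of Theorems \ref{thm:rate} and \ref{thm:pin}}\label{sec:rate}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $\psi(t,x)=\int_x^1(h-u)\diff y$. This function vanishes at $x=0$, at $x=1$ and at $t=0$. By \eqref{eq:id},
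$$
\partial_t\psi=-\tfrac14(h^4-u^4)_x+S_x+r .
$$
Let $\Phi(z)=\sqrt{z^2+\eps^2}$, so that $\Phi'(0)=0$, $|\Phi'|\leq1$ and $0\leq\Phi''\leq1/\eps$. Since $\psi_x=u-h$, an integration by parts gives
$$
\frac{\diff}{\diff t}\int\Phi(\psi)\diff x=\int\Phi''(\psi)\,(h-u)\Big(S-\tfrac14(h^4-u^4)\Big)\diff x+\int\Phi'(\psi)\,r\diff x .
$$
We have $(h-u)(h^4-u^4)\geq h^3(h-u)^2$, and $S=0$ where $h=0$. By Young's inequality,
$$
\frac{\diff}{\diff t}\int\Phi(\psi)\diff x\leq\frac1\eps\int_{\{h>0\}}\frac{S^2}{h^3}\diff x+\int|r|\diff x .
$$
We integrate in time and apply \eqref{eq:defect}. As $|\psi|\leq\Phi(\psi)$ and $\Phi(0)=\eps\leq C\eps L$, we obtain \eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pin}]
\underline{Step 1: Proof of (a).} Initially $\sigma=0$ on $[s_0,1]$. By the monotonicity of $\sigma$, \eqref{eq:sigma} and H\"older's inequality in time,
$$
(x_*-s_0)\,\sigma(t,x_*)\leq\int_{s_0}^{x_*}\sigma(t,x)\diff x\leq C_*\,\delta(t).
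$$
The claim follows because $m\leq\lambda^{2-2\sigma}$.

\smallskip
\underline{Step 2: Proof of (b).} Fix $0\leq h_0\in H^1$ of mass one, supported in $[0,\frac14]$, and let $E=\frac12\|h_0\|_{H^1}^2$. Let $u$ be the corresponding solution of \eqref{eq:PME}, and choose $T$ with $\int_{3/4}^1u(T)\diff x\geq\frac18$. Let $h$ solve \eqref{eq:TF} with parameters $(\eps',\lambda)$ and initial condition $h_0$. By (a), there are $K$ and $\lambda_0$ such that $\int_{1/2}^1h(T)\diff x\leq\frac1{16}$ whenever $\eps'L\geq K$ and $\lambda\leq\lambda_0$. In that case $\mathcal W_1(h(T),u(T))\geq\frac1{64}$.

Given $\eps$ with $\eps L\leq1$, choose an integer $j$ with $K\leq j\eps L\leq K+1$ and put $\eps'=j\eps$. After decreasing $\lambda_0$, we have $\lambda\leq\eps'\leq\frac12$. Extend $h$ and $u$ evenly and $2$-periodically in $x$. Then $h(j^2t,jx)$ solves \eqref{eq:TF} on $(0,1)$ with parameters $(\eps,\lambda)$ and the same $E$, and $u(j^2t,jx)$ solves \eqref{eq:PME}. At time $T/j^2$ their distance is at least $\frac1{64j}\geq\frac{\eps L}{64(K+1)}$.
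\end{proof}

\section{Proofs of Theorem \ref{thm:CV} and Corollary \ref{cor}}\label{sec:CV}

In the first two subsections $\eps=\eps_k\to0$ and $\eps L\to\kappa\in(0,\infty)$. We often omit the index $k$. Constants do not depend on $k$.

\subsection{The front at a fixed time}
For a probability density $u$ on $(0,1)$ we define the edge of its support and its height there by
$$
b=\max\operatorname{supp}u,\qquad \Lambda=\lim_{\eta\to0}\|u\|_{L^\infty(b-\eta,\,b)}\in[0,\infty].
$$

\begin{proposition}\label{prop:front}
Let $h_k$ be profiles with $D+\eps N\leq K$ and $h_k\rightharpoonup u$ in $L^2$. Let $\phi:[0,1]\to[0,1]$ be smooth and nonincreasing, equal to $1$ near $[0,b]$ and to $0$ on $[x_*,1]$, where $x_*<1$. Then
\begin{gather}
\liminf_{k\to\infty}\ \eps\int\phi\,n\diff x\geq\tfrac13\Lambda^3,\label{eq:lower}\\
\limsup_{k\to\infty}\ \eps\int\phi\,\big(\gamma hw-\tfrac34n\big)\diff x\leq\tfrac1{12}\Lambda^3.\label{eq:upper}
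\end{gather}
\end{proposition}

\begin{proof}
Put $\theta=-\eps h_x$ and $Q=\eps^2hh_{xx}$, so that
$$
2\Pi=h^2+\theta^2-2Q,\qquad \eps^3B=\tfrac13\theta^3-\theta Q .
$$
By \eqref{eq:B2} and Lemma \ref{lem:key}, we have $|\theta|\leq C$ on $[0,1]$ and $\eps\gamma\leq C$ on $[0,x_*]$. The bound on $\eps N$ gives
\begin{equation}\label{eq:small}
\int h\theta^2\diff x\leq K\eps,\qquad\int|Q|\diff x\leq\sqrt{K\eps},\qquad\int_{\{h>0\}}\frac{Q^2}{\eps h}\diff x\leq K .
\end{equation}
We fix a small $a>0$ and set $\eta=a^8$. The letter $\omega$ denotes any quantity with $\lim_{a\to0}\limsup_{k\to\infty}|\omega|=0$. Note that $m_k$ converges uniformly to $\int_x^1u\diff y$.

\smallskip
\underline{Step 1: Two kinds of good points.} Suppose that $h(y)=a$, $h(y')=a^2$ and $a^2\leq h\leq a$ on $[y,y']$. Then
$$
\int_y^{y'}\frac{\diff x}{\eps h}\geq c\int_y^{y'}\frac{|h_x|}h\diff x\geq c\log\frac1a .
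$$
By \eqref{eq:small}, there is $x_1\in[y,y']$ with $Q(x_1)^2\leq C/\log(1/a)$. We call such a point a \emph{foot} and write $\theta_1=\theta(x_1)$.

Next, consider sets $U_k\subset\{h_k\geq a^2\}$ whose measures are bounded below as $k\to\infty$. By \eqref{eq:small}, they contain points $z=z_k$ with $\theta(z)\to0$ and $Q(z)\to0$. We call these points \emph{flat}.

\smallskip
\underline{Step 2: Almost conserved quantities.} Let $x_1$ be a foot, let $z\in[x_1-2\eta,x_1]$, and suppose that $h\geq a^2$ on $[z,x_1]$. The Cauchy--Schwarz inequality gives
$$
\int_z^{x_1}(1+h)|w|\diff x\leq\frac{C\sqrt\eta}{a^3}=Ca,\qquad
\eps\int_z^{x_1}|hh_xw|\diff x\leq\frac{\eps\sqrt{DN}}{a^2}\leq\frac{K\sqrt\eps}{a^2}.
$$
Hence \eqref{eq:id} yields
\begin{gather}
h(z)^2+\theta(z)^2-2Q(z)=\theta_1^2+\omega,\label{eq:c1}\\
\eps\int_z^{x_1}n\diff x=\tfrac13\theta_1^3-\tfrac13\theta(z)^3+\theta(z)Q(z)+\omega .\label{eq:c2}
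\end{gather}
We use these relations in two situations.

If $z$ is flat, then \eqref{eq:c2} and $n\geq0$ show that the negative part of $\theta_1$ is $\omega$. So
\begin{equation}\label{eq:meniscus}
\theta_1=h(z)+\omega,\qquad\eps\int_z^{x_1}n\diff x=\tfrac13\theta_1^3+\omega .
\end{equation}

Suppose instead that $h(z)=h(x_1)$ and $\theta(z)\leq0<\theta_1$. The pressure $h-Q/h$ has derivative $-w$, so $Q(z)=Q(x_1)+\omega=\omega$. Then \eqref{eq:c1} gives $\theta(z)=-\theta_1+\omega$, and
\begin{equation}\label{eq:droplet}
\eps\int_z^{x_1}n\diff x=\tfrac23\theta_1^3+\omega .
\end{equation}
These two situations correspond to a meniscus and to a droplet, respectively.

\smallskip
\underline{Step 3: Proof of \eqref{eq:lower}.} We may assume $\Lambda>0$. Let $0<\ell<\Lambda$ and $a<\ell$. The set $U=\{u>\ell\}\cap(b-\eta,b)$ has positive measure, and $\int_U(h_k-\ell)\diff x$ has a positive limit. Since $h_k$ is bounded in $L^2$, the measure of $U\cap\{h_k>\ell\}$ is bounded below. Take a flat point $z$ in this set.

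As $\int_b^{b+\eta}h_k\diff x\to0$, there is a first point $y'\in(z,b+\eta)$ with $h(y')=a^2$. Let $y$ be the last point before $y'$ where $h=a$, and take a foot $x_1\in[y,y']$. For small $a$ we have $\phi=1$ on $[z,x_1]$. Now \eqref{eq:meniscus} gives $\eps\int\phi n\diff x\geq\frac13\ell^3+\omega$. Letting $k\to\infty$, $a\to0$ and $\ell\to\Lambda$ proves \eqref{eq:lower}. In particular, $\Lambda<\infty$.

\smallskip
\underline{Step 4: Reduction of \eqref{eq:upper} to the slope at a foot.} Let $y$ be the last point of $[0,x_*]$ with $h(y)\geq a$. It exists because $\int_0^{x_*}h_k\diff x\to1$. If $h>a^2$ on $[y,x_*]$, set $x_1=x_*$. Otherwise, let $y'$ be the first point after $y$ with $h(y')=a^2$, and let $x_1\in[y,y']$ be a foot. In both cases
$$
m(x_1)+\lambda^2=\frac{h(x_1)^2}{2\gamma(x_1)}\geq c\,a^4\eps .
$$
So \eqref{eq:gamma} gives $\eps\int_0^{x_1}\gamma h|w|\diff x\to0$. This settles the first case, and we continue with the second.

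We multiply \eqref{eq:key} by $\eps\phi$ and integrate over $(x_1,x_*)$. On this interval $h\leq a$. Using $\mu=m+\lambda^2$ as the variable of integration,
$$
\eps\int_{x_1}^{x_*}h\gamma^2\diff x\leq\eps\int_0^\infty\min\Big(\frac C\eps,\frac{a^2}{2\mu}\Big)^2\diff\mu\leq Ca^2 .
$$
Next, we have
$$
\eps^3A=(\eps\gamma)^2\theta-\tfrac23(\eps\gamma)^3-\eps\gamma\,Q .
$$
Thus $\eps^3|A|\leq C(\eps\gamma+|Q|)$ on $[0,x_*]$. There we also have
$$
\eps\gamma=\eps h\sqrt{\frac{\gamma}{2(m+\lambda^2)}}\leq\frac{C\sqrt\eps\,h}{\sqrt{m+\lambda^2}} .
$$
With \eqref{eq:small}, this gives $\eps^3\int|\phi'A|\diff x\leq C\sqrt\eps$. Finally, $v^2\theta-\frac23v^3\leq\frac13\theta_+^3$ for all $v\geq0$, so $\eps^3A(x_1)\leq\frac13(\theta_1)_+^3+\omega$. Altogether,
$$
\eps\int\phi\,\gamma hw\diff x\leq\tfrac34\,\eps\int_{x_1}^1\phi\,n\diff x+\tfrac13\phi(x_1)(\theta_1)_+^3+\omega .
$$
Since $\phi$ is nonincreasing and $\phi\leq1$, it remains to prove, for $\theta_1>0$, that
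\begin{equation}\label{eq:remain}
\tfrac13\theta_1^3\leq\tfrac34\,\eps\int_0^{x_1}n\diff x+\tfrac1{12}\Lambda^3+\omega .
\end{equation}

\smallskip
\underline{Step 5: Proof of \eqref{eq:remain}.} We have $m_k(x_1)\leq a+m_k(x_*)=\omega$. By the uniform convergence of $m_k$, it follows that $(b-x_1)_+=\omega$. In particular, $x_1>\eta$.

Suppose first that $h$ takes the value $h(x_1)$ in $[x_1-\eta,x_1)$. As $\theta_1>0$, there is a last such point $z$. It satisfies $\theta(z)\leq0$, and $h\geq h(x_1)$ on $[z,x_1]$. Then \eqref{eq:remain} follows from \eqref{eq:droplet}.

Otherwise, $h\geq h(x_1)\geq a^2$ on $[x_1-\eta,x_1]$. Let $\bar h$ be the mean of $h$ over this interval. It differs by $o(1)$ from the mean of $u$, so $\bar h\leq\Lambda+\omega$. By Markov's inequality, the part of the interval where $h\leq\bar h+a$ has measure at least $\eta a/(\bar h+a)$. Take a flat point $z$ there. By \eqref{eq:meniscus}, $\theta_1\leq\Lambda+\omega$ and $\eps\int_z^{x_1}n\diff x=\frac13\theta_1^3+\omega$. Writing $\frac13=\frac14+\frac1{12}$, we obtain \eqref{eq:remain}.
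\end{proof}

\subsection{Proof of Theorem \ref{thm:CV}}
By \eqref{eq:N}, the integrals $\int_0^\infty(D+\eps N)\diff t$ are bounded.

\smallskip
\underline{Step 1: Compactness.} Let $F=\frac14h^4-S$, so that $F_x=r-J$. At a maximum point of $h$ we have $S\leq0$. At a minimum point we have $S\geq0$ and $h\leq1$. Hence $\|h\|_\infty^4\leq1+4\int|F_x|\diff x$. Since $\int|J|\diff x\leq C\sqrt{D\|h\|_\infty}$, we get
$$
\|h\|_\infty^4+\int|F_x|\diff x\leq C\Big(1+D+\int|r|\diff x\Big).
$$
Fix $T>0$ and put $\Omega_T=(0,T)\times(0,1)$. By \eqref{eq:defect}, the right-hand side is bounded in $L^1(0,T)$. Together with the energy bound, this shows that $h$ is bounded in $L^6(\Omega_T)$. Consequently $J=\sqrt M\cdot\sqrt M\,w$ is bounded in $L^{4/3}(\Omega_T)$, and $S\to0$ in $L^1(\Omega_T)$ by \eqref{eq:defect}.

The functions $m_k$ are bounded in $L^\infty(0,T;H^1)$ and $\partial_tm_k=J_k$. By the Aubin--Lions--Simon lemma, a subsequence converges uniformly on $\overline{\Omega_T}$, for every $T$. Thus $h_k(t)\rightharpoonup u(t)$ in $L^2$ for all $t$, and the convergence is locally uniform in $\mathcal W_1$. Moreover, for $0<y<1$,
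$$
\int_0^T\!\!\int_0^{1-y}|h(t,x+y)-h(t,x)|^4\diff x\diff t\leq4y\,\|F_x\|_{L^1(\Omega_T)}+8\|S\|_{L^1(\Omega_T)} .
$$
Averages of $h_k$ over intervals of fixed length converge uniformly. It follows that $h_k\to u$ in $L^4(\Omega_T)$. We may also assume that $J_k\rightharpoonup\bar J$ in $L^{4/3}(\Omega_T)$.

The functions $\sigma_k$ are nonincreasing in $x$ and satisfy $0\leq\sigma_k\leq1+o(1)$. By \eqref{eq:sigma}, they are equicontinuous in time with values in $L^1(0,1)$. So we may assume that $\sigma_k\to\bar\sigma$ in $C([0,T];L^1)$. We define
$$
s(t)=\int\bar\sigma(t,x)\diff x .
$$
This function is continuous and $s(0)=s_0$. Let $b(t)$ and $\Lambda(t)$ be the edge and the height at the edge of $u(t)$. For $x<b(t)$ the limit of $m_k(t,x)$ is positive, so $\bar\sigma(t,x)=1$. Therefore $b(t)\leq s(t)$, that is, $u=0$ for $x>s(t)$.

\smallskip
\underline{Step 2: The flux in \eqref{eq:entropy} is negligible.} We have $\int|g'(h)J|\diff x\leq C\sqrt D$. By \eqref{eq:B2},
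$$
\eps^3\int|hh_xh_{xx}|\diff x\leq C\sqrt\eps\,D^{1/5}(\eps N)^{1/2} .
$$
To treat $h_x^3$ we split the domain at the height $h=\delta$. Then \eqref{eq:B1} and \eqref{eq:N} give
$$
\eps^3\int_0^T\!\!\int|h_x|^3\diff x\diff t\leq C\sqrt{T(\delta+\lambda)}+\frac{C\eps}\delta .
$$
Since $\delta$ is arbitrary, $\eps\,(g'(h)J+\eps^2B)\to0$ in $L^1(\Omega_T)$. So the bounded functions $\chi_k=g(h_k)/L$ satisfy
\begin{equation}\label{eq:chi}
\kappa\Big[\int\zeta\chi_k\diff x\Big]_{t_1}^{t_2}=\eps\int_{t_1}^{t_2}\!\!\int\zeta n\diff x\diff t+o(1),\qquad\zeta\in C^1[0,1].
\end{equation}
By the assumptions on the initial conditions, $\chi_k(0)\to\mathbf 1_{(0,s_0)}$ in $L^1$.

\smallskip
\underline{Step 3: Comparison of the two lengths.} Fix $t<T_*$. Let $\chi$ be the weak-$*$ limit of $\chi_k(t)$ along any further subsequence. For $x<x'$, Jensen's inequality and $m\leq\lambda^{2-2\sigma}$ give
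$$
\frac1{x'-x}\int_x^{x'}\chi_k(t)\diff y\leq\frac1L+\frac1L\log\Big(1+\frac{\lambda^{1-2\sigma_k(t,x)}}{x'-x}\Big)\leq\big(2\sigma_k(t,x)-1\big)_++o(1).
$$
By monotonicity, $\sigma_k(t,x)\to\bar\sigma(t,x)$ for a.e. $x$. Hence
\begin{equation}\label{eq:order}
\chi\leq(2\bar\sigma(t)-1)_+\leq\bar\sigma(t)\qquad\text{a.e. in }(0,1).
\end{equation}

Let $\phi$ be a cutoff as in Proposition \ref{prop:front} which equals $1$ near $[0,\max_{[0,t]}s]$. By \eqref{eq:chi},
\begin{equation}\label{eq:Y}
Y:=\lim\ \eps\int_0^t\!\!\int\phi\,n\diff x\diff\tau=\kappa\Big(\int\phi\chi\diff x-s_0\Big).
\end{equation}
For $\delta>0$ consider the following functions of time:
$$
P_k=\eps\int\phi\,n\diff x+\delta(D+\eps N),\qquad
R_k=\eps\int\phi\,\big(\gamma hw-\tfrac34n\big)\diff x-\delta(D+\eps N).
$$
By \eqref{eq:gamma} and \eqref{eq:B2}, $\eps\int\phi\gamma h|w|\diff x\leq C(1+D)^{3/5}$. Therefore
$$
P_k\geq\delta(D+\eps N),\qquad R_k\leq C_\delta-\tfrac\delta2(D+\eps N).
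$$
At a fixed time, $D+\eps N$ is thus bounded along any subsequence on which $P_k$ or $R_k$ is bounded. Proposition \ref{prop:front} shows that $\liminf P_k\geq\frac13\Lambda^3$ and $\limsup R_k\leq\frac1{12}\Lambda^3$ a.e. in $(0,t)$. We apply Fatou's lemma to $P_k$ and to $C_\delta-R_k$, and then let $\delta\to0$. Using the first part of \eqref{eq:sigma}, we obtain
\begin{equation}\label{eq:chain}
\kappa\Big(\int\phi\,\bar\sigma(t)\diff x-s_0\Big)\leq\frac34Y+\frac1{12}\int_0^t\Lambda^3\diff\tau\leq Y .
\end{equation}

By \eqref{eq:order} and \eqref{eq:Y}, the left-hand side of \eqref{eq:chain} is at least $Y$. So both inequalities in \eqref{eq:chain} are equalities, and so are those in \eqref{eq:order} on $\{\phi>0\}$. This set can be taken arbitrarily close to $(0,1)$. Since $(2z-1)_+<z$ for $0<z<1$, the monotone function $\bar\sigma(t)$ takes only the values $0$ and $1$. We conclude that
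\begin{equation}\label{eq:concl}
\chi=\bar\sigma(t)=\mathbf 1_{(0,s(t))},\qquad\kappa\,(s(t)-s_0)=\frac13\int_0^t\Lambda^3\diff\tau .
\end{equation}
In particular, $s$ is nondecreasing on $[0,T_*)$, and $\chi$ does not depend on the further subsequence.

\smallskip
\underline{Step 4: The equation behind the front.} Let $t_1<t_2<T_*$ and $x_0<s(t_1)$, and put $\mathcal O=(t_1,t_2)\times(0,x_0)$. Choose $\zeta\geq0$ equal to $1$ on $[0,x_0]$ and supported in $[0,s(t_1))$. By \eqref{eq:concl}, the left-hand side of \eqref{eq:chi} tends to zero. Hence $\eps\iint_{\mathcal O}n\to0$, and \eqref{eq:B2} gives
$$
\eps^2\iint_{\mathcal O}h|h_x|^3\leq\Big(\eps\iint_{\mathcal O}n\Big)^{1/2}\Big(\eps^3\iint_{\mathcal O}hh_x^4\Big)^{1/2}\to0 .
$$
So $r\to0$ in $L^1(\mathcal O)$. Such rectangles cover $\{x<s(t),\,0<t<T_*\}$. Passing to the limit in \eqref{eq:id}, we find $\bar J=-\frac14\partial_xu^4$ in this set. On $\{x>s(t)\}$ we have $M(h_k)\to0$ in $L^1$, so $\bar J=0$ there. This proves (i). The weak form of $\partial_th_k+\partial_xJ_k=0$ now gives (ii).

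By (i), for a.e. $t$ the function $u(t)$ is uniformly continuous on $(0,s(t))$. If $b(t)=s(t)$, then $\Lambda(t)=u(t,s(t)-)$. If $b(t)<s(t)$, both numbers are zero. Thus \eqref{eq:concl} is exactly \eqref{eq:CV}.\qed

\subsection{Proof of Corollary \ref{cor}}
Sufficiency follows from Theorem \ref{thm:rate}. Conversely, suppose that $h_k(t)\to u(t)$ for all $t$ and that $\eps_kL_k\to\kappa\in(0,\infty]$ along a subsequence. If $\kappa=\infty$, then $u(t)$ is supported in $[0,s_0]$ for all $t$, by Theorem \ref{thm:pin}(a). If $\kappa<\infty$, Theorem \ref{thm:CV} applies to $u$. Since $u$ is continuous and vanishes for $x>s(t)$, the law \eqref{eq:CV} gives $s\equiv s_0$ and $T_*=\infty$. So again $u(t)$ is supported in $[0,s_0]$ for all $t$. Both cases contradict $u(t)\to1$.\qed

\appendix
\section{Construction of solutions}\label{app}

We recall the scheme of \cite{BF,BBD,BP96} and check that gravity enters its estimates with a favourable sign. The parameters $\eps$ and $\lambda$ are fixed. Replace $M$ by $M_\delta$, where $1/M_\delta=1/M+\delta/h^4$. Take smooth compatible initial conditions $h_{0,\delta}\geq\delta^{1/4}$ of mass one which converge to $h_0$ in $H^1$. Let $G_\alpha''=h^\alpha/M_\delta$ with $G_\alpha(1)=G_\alpha'(1)=0$. Smooth positive solutions satisfy $\frac{\diff}{\diff t}\mathcal E=-\int M_\delta w^2\diff x$ and
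$$
\frac{\diff}{\diff t}\int G_\alpha(h)\diff x=-\int\Big(h^\alpha h_x^2+\eps^2h^\alpha h_{xx}^2+\frac{\alpha(1-\alpha)}3\eps^2h^{\alpha-2}h_x^4\Big)\diff x .
$$

The energy identity gives uniform H\"older bounds, with exponent $\frac12$ in $x$ and $\frac18$ in $t$. The case $\alpha=0$ bounds $\int h^{-2}\diff x$ for fixed $\delta$. As in \cite{BF}, these two facts keep the approximate solutions positive, so they are global. A subsequence converges locally uniformly as $\delta\to0$, and smoothly on $\{h>0,\,t>0\}$. The flux is small in $L^2$ wherever $h$ is small. Hence the limit satisfies $(\mathrm A_3)$, while the bounds on the energy and the dissipation pass to the limit by lower semicontinuity.

For $\alpha=\frac12$ the initial entropies are bounded uniformly in $\delta$. Therefore $v=h^{5/4}$ belongs to $L^2(0,T;H^2)$, with $v_x=0$ at the endpoints. For a.e. $t$, the function $v(t)$ is thus nonnegative and of class $C^{1,1/2}$, which implies $|v_x|\leq C(t)\,v^{1/3}$. Equivalently, $|h_x|\leq C(t)\,h^{1/6}$. So $h(t)\in C^1[0,1]$, and $(\mathrm A_1)$ holds.

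\end{document}
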